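# The optimal speed-up from initial conditions in the stochastic Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how much the initial condition can accelerate Glauber dynamics for the Ising model on the torus $(\mathbb Z/n\mathbb Z)^d$. In dimension one, where the dynamics is a noisy voter model, Caddeo and Lubetzky (2025) showed that no deterministic initial state mixes more than twice as fast as the worst one. Their proof uses a random walk duality that the Ising model lacks for $d\ge2$.

Here we prove this bound in every dimension and at every temperature above the critical one. It also holds for random initial states generated by any local rule of range $o(\log n)$, and in that class the factor $2$ is sharp. For $\beta\le\min\{\beta_0,\frac1{5d}\}$, with $\beta_0$ an absolute constant, we confirm the conjecture of Lubetzky and Sly that the checkerboard is the fastest deterministic state, and show that i.i.d. spins are asymptotically exactly twice as fast as the worst case. In high dimension this range contains a dynamical phase transition.

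## 1. Introduction

Let $\mathbb T=(\mathbb Z/n\mathbb Z)^d$ and $N=n^d$. Glauber dynamics for the Ising model at inverse temperature $\beta>0$ is the Markov chain $(X_t)$ on $\{\pm1\}^{\mathbb T}$ in which every site $v$ is updated at rate $1$. The new spin has mean $\tanh(\beta S_v)$, where $S_v$ is the sum of the neighboring spins. The stationary distribution is the Ising measure $\mu_n$. For an initial law $\nu$ and $0<\epsilon<1$, put
$$t_{\rm mix}^\nu(\epsilon)=\inf\{t:\|\mathbb P_\nu(X_t\in\cdot)-\mu_n\|_{\rm tv}\le\epsilon\}.$$

We assume throughout that $\beta<\beta_c(d)$. The dynamics on $\mathbb Z^d$ then has a unique stationary measure $\mu$. Let $P_t$ be its semigroup, let $m_t$ be the magnetization at time $t$ from the all-plus state, and let
$$\gamma=-\lim_{t\to\infty}t^{-1}\log m_t\in(0,1].$$
Lubetzky and Sly [LS13, LS16] proved that the worst-case mixing time is $\sim\frac1{2\gamma}\log N$ for every fixed $\epsilon$, so there is cutoff.

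The effect of the initial state is well understood on the cycle.

(a) The uniform law $\mathcal U$ mixes at time $\frac1{4\gamma}\log N$, while almost every deterministic state is as slow as the worst one [LS16].

(b) The alternating state mixes at time $\max\{\frac1{4-2\gamma},\frac1{4\gamma}\}\log N$ [LS21].

(c) No deterministic state is faster than the alternating one. This was conjectured in [LS21] and completed by Caddeo and Lubetzky [CL25], who proved the universal lower bound $\frac1{4\gamma}\log N$.

All three results use the fact that for $d=1$ the dynamics is a noisy voter model, dual to coalescing random walks. The work [CL25] treats noisy voter models on many other graphs, but on tori of dimension $d\ge2$ these differ from the Ising dynamics. For the latter, [LS17] shows that as $\beta\to0$, the law $\mathcal U$ is at least $2-o(1)$ times faster than the worst case, and almost every state is at most $1+o(1)$ times faster. General criteria such as [PS26] give cutoff from arbitrary initial states but do not locate it. In [LS21] it was conjectured that the checkerboard $\mathsf x_{\rm alt}(v)=(-1)^{v_1+\dots+v_d}$ is the fastest deterministic state for all $d$ and all $\beta<\beta_c$.

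### 1.1. Results

Call an initial law *$r$-local* if it is the law of
$$X_0(v)=F_v\big((U_{v+y})_{|y|\le r}\big),$$
where the $U_v$ are i.i.d. uniform on $[0,1]$ and the $F_v$ are arbitrary measurable functions. Deterministic states and product measures are $0$-local. Our main theorem extends the lower bound of [CL25] to the whole high-temperature phase in all dimensions.

**Theorem 1.1.** *Fix $d\ge1$, $0<\beta<\beta_c(d)$ and $0<\epsilon<1$. If $\nu_n$ is $r_n$-local with $r_n=o(\log N)$, then*
$$t_{\rm mix}^{\nu_n}(\epsilon)\ge\frac{1-o(1)}{4\gamma}\log N .$$
*In particular, no deterministic initial state is asymptotically more than twice as fast as the worst one.*

The condition on $r_n$ cannot be relaxed. With $r_n=C\log N$, coupling from the past produces a law within $o(1)$ of $\mu_n$.

Call a local law *homogeneous* if $r$ and $F_v=F$ depend neither on $v$ nor on $n$. Such a law is also defined on $\mathbb Z^d$, and we set
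$$\kappa_\nu=\sup\{\kappa:\ \nu P_tf-\mu f=O(e^{-\kappa t})\text{ for every local function }f\}.$$

**Theorem 1.2.** *Fix $d\geq1$, $0<\beta<\beta_c(d)$ and $0<\epsilon<1$. Every homogeneous local law $\nu$ has cutoff, with*
$$t_{\rm mix}^\nu(\epsilon)\sim\max\Big\{\frac1{2\kappa_\nu},\frac1{4\gamma}\Big\}\log N .$$
*If $\nu$ is invariant under the global spin flip, as $\mathcal U$ is, then $\kappa_\nu>\gamma$. Moreover, for every $\kappa<2\gamma$ there is a homogeneous local law with $\kappa_\nu\ge\kappa$.*

Together, the two theorems identify the best possible local warm start.

**Corollary 1.3.** *If $0<\beta<\beta_c(d)$ and $1\ll r_n\ll\log N$, then the infimum of $t_{\rm mix}^\nu(\epsilon)$ over $r_n$-local laws is $\sim\frac1{4\gamma}\log N$, half the worst-case mixing time.*

We next turn to the conjecture of [LS21].

**Theorem 1.4.** *There is an absolute constant $\beta_0>0$ such that the following holds for all $d\ge1$ and $0<\beta\le\min\{\beta_0,\frac1{5d}\}$. We have $\gamma=1-2d\beta+O(\beta)$, and there is $\gamma_\pi=1+2d\beta+O(\beta)$ such that, for fixed $\epsilon$,*
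$$t_{\rm mix}^{\mathcal U}(\epsilon)\sim\frac1{4\gamma}\log N,\qquad t_{\rm mix}^{\mathsf x_{\rm alt}}(\epsilon)\sim\max\Big\{\frac1{2\gamma_\pi},\frac1{4\gamma}\Big\}\log N\quad(n\text{ even}).$$
*The $O(\beta)$ terms have absolute constants. No deterministic initial state is asymptotically faster than $\mathsf x_{\rm alt}$.*

For large $d$ we have $\beta_c\sim\frac1{2d}$, and the two terms in the maximum cross at $\beta\sim\frac1{6d}$. Thus Theorem 1.4 covers a dynamical phase transition, past which a deterministic state attains the bound of Theorem 1.1. We do not prove the conjecture for the remaining $\beta<\beta_c$; see Section 6.

Finally, fast deterministic states are always rare.

**Proposition 1.5.** *For $0<\beta<\beta_c(d)$, all but a $o(1)$-fraction of the states $\mathsf x_0$ have $t_{\rm mix}^{\mathsf x_0}(\epsilon)\sim\frac1{2\gamma}\log N$.*

### 1.2. Heuristics and main proof ideas

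*The correlation time.* Mixing occurs when the local marginals are within roughly $N^{-1/2}$ of equilibrium. A good initial state can avoid exciting the slow modes of rate $\gamma$. It must still build up the equilibrium covariances, and the deficit in these should decay like $e^{-2\gamma t}$. As in [CL25], we use covariances as distinguishing statistics. In the voter model the deficit has a sign, by duality. We have no such inequality here, so we must rule out that a carefully designed state cancels the leading term.

*Proof ideas, lower bound.* We weight the covariance at displacement $x$ by $e^{zx_1}$. The leading term of the deficit is then an amplitude times $e^{2\Lambda(z)t}$, where $\Lambda(z)$ is the growth rate of an exponentially weighted disagreement. If mixing were too fast, the amplitude would nearly vanish for small $z$. But it is meromorphic in $z$, with a pole at the point $\xi_*>0$ where $\Lambda(\xi_*)=0$. The residue there is an equilibrium quantity, which no local initial condition can alter. Analytic continuation gives a contradiction.

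*Proof ideas, spectral input.* Two distant disagreements evolve almost independently, and the second one costs a factor $e^{-\gamma t}$. This yields a Lasota–Yorke inequality, to which we apply the classical spectral theory of transfer operators. It shows that $\Lambda$ is analytic. It also shows that only finitely many translation-invariant modes decay more slowly than any given rate below $2\gamma$. A fixed point argument produces a local law that avoids them all.

*Proof ideas, upper bounds.* The passage from local marginals to total variation follows [LS13, LS14]. For Theorem 1.4 we use a modified spin that evolves linearly. This is a form of the one-particle invariant subspace constructed by Minlos [Mi96] at small $\beta$.

### 1.3. Organization of the paper

Section 2 develops the spectral theory. Section 3 applies it to specific initial conditions on $\mathbb Z^d$. The upper bounds on mixing are proved in Section 4, and the lower bounds, including Theorem 1.1, in Section 5. Section 6 lists open problems.

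## 2. Properties of the disagreement operator

### 2.1. Notation and preliminaries

We write $|x|$ for the $\ell^1$ norm, $B_v(R)$ for balls, and $\sigma_A=\prod_{v\in A}\sigma_v$. Let $(\theta_x\sigma)_y=\sigma_{x+y}$ and $\tau_xf=f\circ\theta_x$. Let $\partial_xf=\frac12(f(\sigma^{x,+})-f(\sigma^{x,-}))$, where $\sigma^{x,\pm}$ is $\sigma$ with the spin at $x$ set to $\pm$. The generator and its carré du champ are
$$\mathcal Lf=\sum_v(\tanh\beta S_v-\sigma_v)\partial_vf,\qquad \Gamma(f,g)=\mathcal L(fg)-f\mathcal Lg-g\mathcal Lf=\sum_vc_v\,\partial_vf\,\partial_vg,$$
with $c_v=2(1-\sigma_v\tanh\beta S_v)>0$. For continuous $f$, define the submultiplicative norms
$$\|f\|_p=\|f\|_\infty+\sup_u(1+|u|)^p\|\partial_uf\|_\infty .$$
Let $\mathcal F$ be the algebra of continuous functions for which $\|\partial_uf\|_\infty$ decays faster than any exponential in $|u|$. Local functions are dense in $\mathcal F$ for each $\|\cdot\|_p$. Constants $C,c>0$ may depend on $d$ and $\beta$ unless stated otherwise.

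We use the monotone coupling, in which each update carries a uniform mark and yields $+$ when the mark is at most $\frac12(1+\tanh\beta S_v)$. Then $m_t$ is the probability that the all-plus and all-minus copies disagree at the origin, and $m_t\ge e^{-t}$.

A *chain of length $j$* is a path $v_0,\dots,v_j$ such that $v_1,\dots,v_j$ are updated at increasing times. Information travels only along chains. In a time interval of length $t$,
$$\mathbb P(\text{a chain of length $j$ starts at }v)\le(2dt)^j/j!\,,\tag{2.1}$$
and the same holds for chains ending at $v$. In particular $P_t\mathcal F\subset\mathcal F$.

We need two known facts about the high-temperature phase.

**Fact 2.1.** *Let $\beta<\beta_c$.*

(i) *We have $m_t\le Ce^{-ct}$* ([MO94] with [DSS23]; see also [LS16]).

(ii) *On boxes $V$ with free boundary, the log-Sobolev constant is bounded below uniformly in $V$* [BD24, Thm. 1.1]. *Hence, by* [DS96, Thm. 3.7], *$\|P^V_sf\|_\infty\le3\|f\|_{L^2(\mu_V)}$ for $s\ge C\log|V|$.*

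An $r$-local law on $\mathbb T$ lifts to $\mathbb Z^d$: repeat the $F_v$ periodically and keep the $U_v$ independent. We use the same letter for the lift. We let $X_\infty$ denote a stationary sample.

**Lemma 2.2.** *Let the initial law be $r$-local, $t\in[0,\infty]$ and $R\ge2r$. With probability at least $1-Ce^{-cR}$, the spin $X_t(v)$ equals a function of the updates and the variables $U_u$ in $B_v(R)$. If $n>10R$, the same function works on $\mathbb T$ and on $\mathbb Z^d$.*

*Proof.* Let $t_0=R/(20d)$. By (2.1), a chain of length $R/2$ ends at $v$ in a given interval of length $t_0$ with probability at most $Ce^{-cR}$. If $t\le t_0$, run the dynamics in $B_v(R/2)$ from $X_0$. If $t>t_0$, run it in that ball from the all-plus state, starting $t_0$ time units before the end. By monotonicity this adds at most $m_{t_0}+Ce^{-cR}$ to the error. ∎

In particular, covariances decay exponentially beyond distance $10r$, uniformly in $t$. We will mostly apply the lemma with $R=L:=\lceil\log^2N\rceil$. The error is then smaller than every power of $N$.

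### 2.2. A Lasota–Yorke inequality

Let $X^\pm_t$ be the coupled dynamics on $\mathbb Z^d$ from $\sigma^{0,\pm}$, and let $D$ be the finite set on which they differ at time $t$. Let $\prec$ be the lexicographic order. For $x\in D$, let $Y^x$ equal $X_t^+$ on $\{y\preceq x\}$ and $X_t^-$ elsewhere. Telescoping gives
$$\partial_0P_tf(\sigma)=\mathbb E\sum_{x\in D}\partial_xf(Y^x).$$
For $\zeta\in\mathbb C^d$, $f\in\mathcal F$, and $g$ a continuous function of the spins off the origin, define
$$\nabla^\zeta f=\sum_xe^{\zeta\cdot x}\partial_0\tau_xf,\qquad Q_t^\zeta g(\sigma)=\mathbb E\sum_{x\in D}e^{\zeta\cdot x}g(\theta_xY^x).$$
We write $\nabla=\nabla^0$. Since $\partial_y\tau_xf=\tau_y\partial_0\tau_{x-y}f$,
$$\nabla^\zeta P_tf=Q_t^\zeta\nabla^\zeta f .\tag{2.2}$$
Put
$$q_t^\zeta=Q_t^\zeta1=\sum_xe^{\zeta\cdot x}\partial_0P_t\sigma_x\in\mathcal F .$$
By (2.2), $Q_s^\zeta q_t^\zeta=q_{s+t}^\zeta$. For real $\xi$ the operator $Q_t^\xi$ is positive and $q^\xi_t\ge e^{-t}$. So $\Lambda(\xi)=\lim t^{-1}\log\|q_t^\xi\|_\infty$ exists by submultiplicativity.

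Let $Jg(\sigma)=(1+\sigma_0)g(\sigma')$, where $\sigma'$ is $\sigma$ with all spins at $y\succ0$ set to minus. Telescoping from the all-minus state shows that $f-\sum_x\tau_xJ\partial_0\tau_{-x}f$ is constant. Now let $\zeta\in\{0,(i\pi,\dots,i\pi)\}$. Call a signed measure $\Delta$ *$\zeta$-invariant* if it has mass $0$, has total variation norm at most $2$, and satisfies $\Delta(\tau_xf)=e^{\zeta\cdot x}\Delta(f)$. For such $\Delta$,
$$\Delta(f)=\Delta(J\nabla^\zeta f).\tag{2.3}$$
For $\zeta=0$, both (2.2) and (2.3) hold for all continuous $f$ with $\sum_x\|\partial_xf\|_\infty<\infty$.

Apply (2.3) with $\Delta=\delta_+-\delta_-$ and $f=P_t\sigma_0$ to get $m_t\le\|q_t^0\|_\infty$. Conversely, $\mathbb P(x\in D)\le m_t$ and (2.1) give $\|q^0_t\|_\infty\le C(1+t)^dm_t$. Hence $\Lambda(0)=-\gamma$.

For $p>d$, let $\mathcal B_p$ be the Banach space of continuous functions of the spins off the origin with $\|g\|_p<\infty$. Its unit ball is relatively compact in $\|\cdot\|_\infty$.

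**Lemma 2.3.** *Let $\xi=\operatorname{Re}\zeta$ and $\vartheta=2\cdot3^p\|q_t^\xi\|_\infty\|q_t^0\|_\infty$. Then*
$$\|Q_t^\zeta g\|_p\le\vartheta\|g\|_p+C\|g\|_\infty,$$
*where $C$ is locally bounded in $(t,\zeta)$.*

*Proof.* The function $Q_t^\zeta g$ is continuous and bounded by $\|q_t^\xi\|_\infty\|g\|_\infty$. So it suffices to bound $\partial_uQ^\zeta_tg$ for large $|u|$.

Couple the four copies with $\sigma_0,\sigma_u=\pm$. Let $K_0$ and $K_u$ be the sets reached by chains from $0$ and from $u$. Let $G$ be the event that $K_0\subset B_0(|u|/3)$ and $K_u\subset B_u(|u|/3)$. The contribution of $G^c$ is at most $\|g\|_\infty\mathbb E[\mathbf 1_{G^c}\sum_{x\in K_0}e^{\xi\cdot x}]$. By (2.1), this expectation decays faster than any power of $|u|$.

On $G$, the set $D$ does not depend on $\sigma_u$, and the disagreement set $D'$ created by $\sigma_u$ does not depend on $\sigma_0$. The two versions of each $Y^x$ differ exactly on $D'$, which is at distance at least $|u|/3$ from $x$. So the contribution of $G$ is at most
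$$3^p(1+|u|)^{-p}\|g\|_p\,\mathbb E[ZZ'],\qquad Z=\sum_{x\in D}e^{\xi\cdot x},\quad Z'=|D'|,$$
where we define $D$ with $\sigma_u=+$ and $D'$ with $\sigma_0=+$.

By (2.1), $Z$ and $Z'$ have bounded moments of all orders. With probability tending to $1$ as $|u|\to\infty$, uniformly in $\sigma$, they equal their versions computed from the updates in $B_0(|u|/3)$ and in $B_u(|u|/3)$, respectively. Those versions are independent. Hence $\mathbb E[ZZ']\le\|q_t^\xi\|_\infty\|q_t^0\|_\infty+o(1)$, which proves the lemma. ∎

We use Hennion's theorem [He93] in the following form. Suppose the unit ball of a Banach space is relatively compact for a weaker norm, and $Q$ is bounded in both norms and satisfies an inequality as in Lemma 2.3. Then, outside any disc of radius greater than $\vartheta$, the spectrum of $Q$ consists of finitely many eigenvalues of finite algebraic multiplicity.

### 2.3. The top eigenvalue

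For $z\in\mathbb C$, a superscript $z$ stands for $\zeta=ze_1$, and we write $\Lambda(\xi)$ for $\Lambda(\xi e_1)$.

**Proposition 2.4.** *The function $\Lambda$ extends holomorphically to a complex neighborhood of $\mathbb R$. On this neighborhood there is a holomorphic map $z\mapsto g_z\in\mathcal B_{3d}$ such that, locally uniformly in $z$ and for some $\eta>0$,*
$$q_t^z=e^{\Lambda(z)t}\big(g_z+O(e^{-\eta t})\big)\quad\text{in }\|\cdot\|_{3d}.\tag{2.4}$$
*For real $\xi$, the function $g_\xi$ is strictly positive. The function $\Lambda$ is even, and increases strictly from $-\gamma$ to $\infty$ on $[0,\infty)$. Finally, each $f\in\mathcal F$ satisfies $\nabla P_tf=e^{-\gamma t}(c_fg_0+O(e^{-\eta t}))$ for some constant $c_f$.*

*Proof.* Fix a real $\xi$. Since $\vartheta=e^{(\Lambda(\xi)-\gamma+o(1))t}$, we can choose $T$ so that $Q=Q_T^\xi$ has $\vartheta<\lambda:=e^{\Lambda(\xi)T}$.

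As $Q^j1=q_{jT}^\xi$, the spectral radius of $Q$ on continuous functions is $\lambda$. Its spectral radius on $\mathcal B_{3d}$ is at least $\lambda$. By Hennion's theorem it is attained by an eigenvalue, so it equals $\lambda$.

If $g\ge0$ is not identically zero, then $Qg>0$ everywhere. Indeed, with positive probability the origin is not updated, while extreme marks force any prescribed spins on a finite set of other sites. Like any positive operator on the continuous functions of a compact space, $Q$ has a positive eigenmeasure $\pi$ with $\pi Q=\lambda\pi$. By the preceding remark, $\pi$ has full support.

Let $g$ be an eigenfunction whose eigenvalue has modulus $\lambda$. Then $Q|g|\ge\lambda|g|$, and integrating against $\pi$ gives equality. Thus $|g|$ is a strictly positive eigenfunction. Conjugating $Q/\lambda$ by $|g|$ gives a Markov kernel whose transition measures have full support. By the maximum principle, its only eigenfunctions with unimodular eigenvalue are the constants. Its powers are bounded, so there is no Jordan block. Therefore $\lambda$ is a simple eigenvalue, and the rest of the spectrum lies in a smaller disc.

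Each $z\mapsto Q_s^zg(\sigma)$ is entire, and the operator norms are locally bounded by Lemma 2.3. By Cauchy's formula, $z\mapsto Q_s^z$ is holomorphic in operator norm. Analytic perturbation theory [Ka] gives, in a disc around $\xi$,
$$(Q_T^z)^j=\lambda(z)^j\big(\Pi_z+O(e^{-\eta jT})\big),$$
with $\lambda(z)$ and the rank-one projection $\Pi_z$ holomorphic. Put $\Lambda(z)=T^{-1}\log\lambda(z)$ and $g_z=\Pi_z1$. For real $z$ we have $g_z>0$, since $1$ dominates a multiple of the positive eigenfunction.

For real $z$, the function $Q_s^zg_z=\lim_j\lambda(z)^{-j}q^z_{jT+s}$ is again an eigenfunction of $Q_T^z$, so it equals $a(s)g_z$. The function $a$ is positive, multiplicative and locally bounded, whence $a(s)=e^{\Lambda(z)s}$. By analyticity, $Q_s^zg_z=e^{\Lambda(z)s}g_z$ throughout the disc. This gives (2.4) and, by (2.2), the last assertion. The local definitions agree on the real axis, so they patch together.

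On $\mathbb R$, the function $\Lambda$ is even by reflection symmetry and convex by Hölder's inequality. Since $\beta>0$, we have $\mathbb P(e_1\in D)\ge c$ at time $1$, uniformly in $\sigma$. So $q_j^\xi\ge(ce^\xi)^j$, and $\Lambda$ is unbounded. An even, convex, analytic and unbounded function increases strictly on $[0,\infty)$. ∎

In particular, $q_t^0\asymp e^{-\gamma t}$ uniformly in $\sigma$, and $m_t\le Ce^{-\gamma t}$.

### 2.4. Finitely many slow observables

**Proposition 2.5.** *There is a dense set of $\kappa\in(0,2\gamma)$, called regular, with the following property. There are local functions $f_1,\dots,f_K$ and a constant $C$ such that, for every $\zeta$-invariant $\Delta$, every $f\in\mathcal F$ and all $0\le s\le t$,*
$$|\Delta P_sf|\le C\|f\|_{3d}\,e^{-\kappa s}\Big(1+e^{\kappa t}\max_j|\Delta P_tf_j|\Big).\tag{2.5}$$
*Moreover, there is a finite-dimensional space $E\subset\mathcal B_{2d}$ such that, if $\Delta$ is $0$-invariant and $\Delta(Jg)=0$ for all $g\in E$, then $|\Delta P_sf|\le C\|f\|_{3d}e^{-\kappa s}$ for all $s$.*

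*Proof.* Since $\|\partial_x\partial_yf\|_\infty\le\min(\|\partial_xf\|_\infty,\|\partial_yf\|_\infty)$, we have $\|\nabla^\zeta f\|_{2d}\le C\|f\|_{3d}$. Let $\mathcal G$ be the closure of $\nabla^\zeta\mathcal F$ in $\mathcal B_{2d}$. By (2.2), the operators $Q_t=Q_t^\zeta$ form a semigroup on $\mathcal G$. By (2.3), $\Delta P_tf=\ell(Q_t\nabla^\zeta f)$, where $\ell(g)=\Delta(Jg)$ has norm at most $4$.

Here $\operatorname{Re}\zeta=0$, so $\vartheta\le Ce^{-2\gamma t}$. Given $\kappa_0<2\gamma$, choose $T$ with $\vartheta<e^{-\kappa_0T}$. By Hennion's theorem, for all but finitely many $\kappa\le\kappa_0$, the circle of radius $e^{-\kappa T}$ avoids the spectrum of $Q_T$ on $\mathcal G$, for both values of $\zeta$. For such $\kappa$ we get a splitting $\mathcal G=E\oplus E'$, invariant under all $Q_t$, with $E$ finite-dimensional and
$$\|Q_t|_{E'}\|\le Ce^{-\kappa t},\qquad\|(Q_t|_E)^{-1}\|\le Ce^{\kappa t}.$$
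This proves the last assertion.

By density, there are local $f_j$ such that the $E$-components of the $\nabla^\zeta f_j$ span $E$. Then
$$\|\ell Q_t|_E\|\le C\max_j|\Delta P_tf_j|+Ce^{-\kappa t}.$$
On $E$ we have $\ell Q_s=\ell Q_t(Q_{t-s})^{-1}$, and (2.5) follows. ∎

Say that a law $\nu$ on $\{\pm1\}^{\mathbb Z^d}$ *relaxes at rate $\kappa$* if
$$|\nu P_t\tau_vf-\mu f|\le C\|f\|_{3d}e^{-\kappa t}\qquad\text{for all }v,\ t\text{ and }f\in\mathcal F .$$
Letting $t\to\infty$ in (2.5) shows that a homogeneous local law relaxes at every rate below $\min\{\kappa_\nu,2\gamma\}$.

Suppose that $\nu$ is also flip-invariant, and let $\Delta=\nu-\mu$. By (2.3) and Proposition 2.4,
$$\Delta P_tf=c_fe^{-\gamma t}\Delta(Jg_0)+O(e^{-(\gamma+\eta)t}).$$
For $f=\sigma_0$ the left side vanishes and $c_f=1$, so $\Delta(Jg_0)=0$. Hence $\kappa_\nu>\gamma$, as claimed in Theorem 1.2.

## 3. Applications to specific initial conditions

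### 3.1. Fast local laws

**Proposition 3.1.** *For every regular $\kappa$, some homogeneous local law relaxes at rate $\kappa$.*

*Proof.* For a translation-invariant probability measure $\nu$, let $\ell_\nu$ be the functional $g\mapsto(\nu-\mu)(Jg)$ on $E$. We need a homogeneous local law with $\ell_\nu=0$. The $\ell_\nu$ form a convex set $\mathcal K$ in a finite-dimensional real vector space, and $0=\ell_\mu\in\mathcal K$.

We claim that $0$ is in the relative interior of $\mathcal K$. Otherwise there is $\phi=\operatorname{Re}Jg$, with $g\in E$, such that $\nu\phi\ge\mu\phi$ for all translation-invariant $\nu$, with strict inequality for some $\nu$. By (2.3), $\nabla\phi\not\equiv0$.

Sample $\sigma$ from $\mu$. Independently with probability $p$, reset each spin $\sigma_x$ to $-\operatorname{sign}(\tau_x\nabla\phi(\sigma))$, with $\operatorname{sign}0=1$. The resulting law $\nu_p$ is translation-invariant. Since $\sum_x\|\partial_x\phi\|_\infty<\infty$, telescoping and dominated convergence give
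$$\frac{d}{dp}\Big|_{p=0}\nu_p\phi=-\mu\big(|\nabla\phi|+\sigma_0\nabla\phi\big).$$
This is negative, because $\mu$ has full support and $\nabla\phi$ does not depend on $\sigma_0$. The contradiction proves the claim.

Choose a simplex $S\subset\mathcal K$ with $0$ in its interior relative to $\operatorname{span}\mathcal K$. Mixing measures that realize its vertices, we get an affine family $(\nu_y)_{y\in S}$ with $\ell_{\nu_y}=y$.

Give each site $u$ a uniform label and an independent sample $\eta^u$ from $\nu_y$. Let $u(v)$ be the site of smallest label in $B_v(R)$, and set $X_0(v)=\eta^{u(v)}(v-u(v))$. This defines a homogeneous $R$-local law $\nu_y^R$, which is weakly continuous in $y$.

As $R\to\infty$, all sites in a fixed finite set choose the same $u$ with probability tending to $1$. So the maps $y\mapsto\ell_{\nu_y^R}\in\operatorname{span}\mathcal K$ converge uniformly to the identity. For large $R$, the map $y\mapsto y-\ell_{\nu_y^R}$ sends $S$ into itself. By Brouwer's theorem it has a fixed point, and there $\ell_{\nu^R_y}=0$. ∎

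### 3.2. A spin that evolves linearly

For the rest of this section, $b=2d\beta\le0.4$ and $\beta\le\beta_0$, with $\beta_0$ a small absolute constant. Here $C$ denotes absolute constants.

Expand functions as $f=\sum_A\hat f(A)\sigma_A$. Then $\mathcal L=-\mathcal N+\mathcal W$, where
$$\mathcal N\sigma_A=|A|\sigma_A,\qquad\mathcal W\sigma_A=\sum_{v\in A}\sigma_{A\setminus v}\sum_{j\text{ odd}}t_jb^j\,\mathbb E[\sigma_{v+\mathsf e_1}\cdots\sigma_{v+\mathsf e_j}].$$
Here the $t_j$ are the Taylor coefficients of $\tanh$, so that $\sum|t_j|b^j=\tan b$. The $\mathsf e_i$ are independent steps of simple random walk, whose step distribution we denote by $\mathsf p$.

Let $a=1/300$ and $\operatorname{rad}A=\max_{v\in A}|v|$, and define
$$[f]=\sum_A|\hat f(A)|e^{3a\operatorname{rad}A}.$$
We record three properties of $\mathcal W$.

* **(W1)** The coefficients of $\mathcal W\sigma_A$ have total absolute value at most $|A|\tan b$. Each term increases the radius by at most $1$ and the diameter by at most $2$. Note that $e^{3a}\tan b\le0.43$.
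* **(W2)** If $|A|\ge3$, the terms of degree at most $2$ have total absolute value at most $C\beta$. Indeed, such a term needs $|A|\le j+3$ and some $v+\mathsf e_i\in A$, which has probability at most $j|A|/2d$.
* **(W3)** The part of $\mathcal W\sigma_0$ of degree at least $3$ has norm at most $e^{3a}(\tan b-b)\le0.36b^3$. The part of degree $1$ is within $Cb^2\beta$ of $\beta S_0$, since for $j\ge3$ two of the $\mathsf e_i$ must coincide.

By *symmetric* we mean invariant under permutations and sign changes of the coordinates.

**Lemma 3.2.** *There are a symmetric function $\psi=\sigma_0+\phi$, where $\phi$ has only odd degrees $\ge3$, and a symmetric kernel $h$, such that $\psi_x=\tau_x\psi$ satisfy*
$$\mathcal L\psi=-\psi+\sum_xh(x)\psi_x,\qquad[\mathcal N\phi]\le4.5b^3<0.3,\qquad\sum_x|h(x)-b\mathsf p(x)|e^{3a|x|}\le Cb^2\beta .$$
*Let $\gamma(k)=1-\hat h(k)$ and $\gamma_\pi=\gamma((\pi,\dots,\pi))$. Then $\gamma(0)=\gamma$, and*
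$$\gamma+\tfrac b2(1-\hat{\mathsf p}(k))\le\gamma(k)\le\gamma_\pi .\tag{3.1}$$

*Proof.* Let $\sum_xh_\phi(x)\sigma_x$ be the degree-one part of $\mathcal W(\sigma_0+\phi)$, and let $\Pi$ project on degrees $\ge3$. The equation for $\psi$ reads
$$\phi=(\mathcal N-1)^{-1}\Big(\Pi\mathcal W(\sigma_0+\phi)-\sum_xh_\phi(x)\tau_x\phi\Big).$$
Use the norm $\|\phi\|'=[(\mathcal N-1)\phi]$, for which $[\mathcal N\phi]\le\frac32\|\phi\|'$ and $[\phi]\le\frac12\|\phi\|'$. By (W1) and (W2), on the ball $\|\phi\|'\le3b^3$ the right side has Lipschitz constant at most
$$0.43\cdot\tfrac32+0.43\cdot\tfrac12+C\beta\le0.88 .$$
By (W3) it maps this ball into itself. The unique fixed point is symmetric, and the bound on $h=h_\phi$ follows from (W2) and (W3).

Let $h'=h-b\mathsf p$. By symmetry, for $k\in[-\pi,\pi]^d$,
$$\sum_x|h'(x)|(1-\cos k\cdot x)\le\frac{\|k\|_2^2}{2d}\sum_x|h'(x)|\,\|x\|_2^2\le Cb^2\beta\,(1-\hat{\mathsf p}(k)).$$
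So both $\gamma(k)-\gamma(0)$ and $\gamma_\pi-\gamma(k+(\pi,\dots,\pi))$ are at least $\frac b2(1-\hat{\mathsf p}(k))$.

Finally, (2.2) gives $Q_t^0\nabla\psi=e^{-\gamma(0)t}\nabla\psi$, and $0.7\le\nabla\psi\le1.3$. By positivity of $Q^0_t$, we get $\gamma(0)=\gamma$. ∎

The expansions of $\gamma$ and $\gamma_\pi$ in Theorem 1.4 follow from the bound on $h$.

### 3.3. The uniform and checkerboard initial conditions

**Proposition 3.3.** *The law $\mathcal U$ relaxes at every rate $\kappa<2\gamma$. The state $\mathsf x_{\rm alt}$ relaxes at every rate $\kappa<\min\{\gamma_\pi,2\gamma\}$.*

*Proof.* Let $\nu$ be either law, take $\kappa$ regular, and let $\Delta_t=\nu P_t-\mu$. For a function $y$ of time, put
$$\langle y\rangle^2=\int_0^Te^{2\kappa t}|y_t|^2dt .$$
Let $M_1$, $M_2$ and $M_3$ be the suprema of $e^{-a\operatorname{diam}A}\langle\Delta\sigma_A\rangle$ over $|A|=1$, $|A|=2$ and $|A|\ge3$, respectively. Let $M<\infty$ be their sum. We will show that $M\le C_*$, where $C_*$ denotes constants that may depend on $d,\beta,\kappa$ but not on $T$.

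By Young's inequality, if $\dot y=-\lambda y+f$ with $\lambda>\kappa$, then
$$\langle y\rangle\le\frac{|y_0|}{\sqrt{2(\lambda-\kappa)}}+\frac{\langle f\rangle}{\lambda-\kappa}.\tag{3.2}$$

*Degrees other than two.* Apply (3.2) to $\Delta_t\sigma_A$, with $\lambda=|A|\ge3$. For $|A|\ge4$ we have $0.43|A|/(|A|-\kappa)\le0.86$, since $\kappa\le2$. The same holds for $|A|=3$ in the checkerboard case, where $\kappa\le\frac43+C\beta$. In the uniform case all odd terms vanish. So (W1) and (W2) give
$$M_3\le C_*+C\beta M.$$
The means $y_t(x)=\nu P_t\psi_x$ vanish for $\mathcal U$, and equal $\pm e^{-\gamma_\pi t}\psi(\mathsf x_{\rm alt})$ for the checkerboard. Hence $M_1\le C_*+M_3$.

*Degree two.* Let
$$w_t(x)=\Delta_t(\psi_0\psi_x)-y_t(0)y_t(x),\qquad\rho_t(x)=\Delta_t\Gamma(\psi_0,\psi_x).$$
Thus $w_t$ is a difference of covariances. It is symmetric, and it is summable uniformly in $t$ by Lemma 2.2. In both cases even functions have translation-invariant means, so
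$$\dot w=-2w+2h*w+\rho .\tag{3.3}$$

We have $\Gamma(\sigma_A,\sigma_{B+x})=\sigma_{A\triangle(B+x)}\sum_{v\in A\cap(B+x)}c_v$. This vanishes unless $|x|\le\operatorname{rad}A+\operatorname{rad}B$, and $\sum_x|A\cap(B+x)|=|A||B|$. The pair $A=B=\{0\}$ contributes only $\Delta c_0$, at $x=0$. The bound on $[\mathcal N\phi]$ therefore gives
$$\langle\rho(0)\rangle\le CbM,\qquad\sum_{x\ne0}e^{a|x|}\langle\rho(x)\rangle\le Cb^3M .\tag{3.4}$$

Next expand $\psi_0\psi_x-\sigma_0\sigma_x$ for $x\ne0$. Pairs with $A\cap(B+x)=\emptyset$ give terms of degree at least $4$. The overlapping pairs have total weight at most $Cb^3$ when summed over all $x\ne0$. This weight is symmetric in $x$, and the orbit of $x\ne0$ has at least $2d$ points. So it is at most $Cb^3/d\le C\beta$ for each $x$. Combining this with the bounds on $M_1$ and $M_3$,
$$M\le C_*+C\beta M+C\sup_{x\ne0}e^{-a|x|}\langle w(x)\rangle .\tag{3.5}$$
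We also have $\langle w(x)\rangle\le C_*+Ce^{a|x|}M$. Since $\sigma_0^2=1$, we have the better bound $\langle w(0)\rangle\le C_*+Cb^3M$.

*Large $d$.* Take Fourier transforms in (3.3). By (3.1), (3.2) and (3.4),
$$\langle\hat w(k)\rangle\le C_*+\frac{CM}{1-\hat{\mathsf p}(k)}.$$
The average of $(1-\hat{\mathsf p})^{-2}$ over $[-\pi,\pi]^d$ is finite for $d=5$, and non-increasing in $d$ by Jensen's inequality. Hence $\sum_x\langle w(x)\rangle^2\le C_*+CM^2$ for $d\ge5$. By symmetry, $\langle w(x)\rangle\le C_*+CM/\sqrt d$ for $x\ne0$. So (3.5) gives $M\le C_*$ whenever $d\ge d_0$, for an absolute constant $d_0$.

*Bounded $d$.* Now let $d<d_0$, so that $b\le2d_0\beta_0$ is small. Let $\mathcal E(w)=\frac1{2d}\sum_{\text{edges }xy}(w(x)-w(y))^2$. By (3.1) and (3.3),
$$\tfrac12\tfrac d{dt}\big(e^{2\kappa t}\|w_t\|_{\ell^2}^2\big)\le e^{2\kappa t}\Big(-b\,\mathcal E(w_t)+\sum_xw_t(x)\rho_t(x)\Big).$$
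Integrating, and using (3.4) with the bounds on $\langle w(x)\rangle$,
$$b\int_0^Te^{2\kappa t}\mathcal E(w_t)\,dt\le C_*+\sum_x\langle w(x)\rangle\langle\rho(x)\rangle\le C_*+Cb^3M^2 .$$
Summing along a path from $0$ to $x$ gives $\langle w(x)\rangle\le\langle w(0)\rangle+|x|(C_*+C\sqrt d\,bM)$. If $\beta_0$ is small enough, (3.5) again gives $M\le C_*$.

*Conclusion.* Letting $T\to\infty$, we get $\int_0^\infty e^{2\kappa t}|\Delta_tf|^2dt<\infty$ for every local $f$. Apply (2.5) along times $t\to\infty$ at which the bracket stays bounded. For the uniform law, use $\Delta=\mathcal U-\mu$. For the checkerboard, use the two measures $\frac12(\delta_{\mathsf x_{\rm alt}}+\delta_{-\mathsf x_{\rm alt}})-\mu$ and $\frac12(\delta_{\mathsf x_{\rm alt}}-\delta_{-\mathsf x_{\rm alt}})$. ∎

## 4. Upper bounds

The upper bounds in Theorems 1.2 and 1.4 follow from Section 2.4, Proposition 3.3 and the next result. Its proof adapts the sparse support method of [LS13, LS14].

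**Proposition 4.1.** *Let $\nu$ be a homogeneous local law, or the checkerboard with $n$ even. If $\nu$ relaxes at rate $\kappa$, then $t^\nu_{\rm mix}(\epsilon)\le\frac{1+o(1)}{2\kappa}\log N$.*

*Proof.* Fix $\delta>0$, and let $t=\frac{1+\delta}{2\kappa}\log N$ and $R=\lceil\log^4N\rceil$.

*Step 1: local $L^2$ distance.* Let $f$ depend on the spins in $B_0(R)$. Every configuration of these spins has $\mu$-probability at least $e^{-CR^d}$, so $\|f\|_\infty\le e^{CR^d}\|f\|_{L^2(\mu)}$.

Let $V$ be the box of radius $R'=R^{d+1}$, and let $s_0=C\log|V|=O(\log\log N)$ be as in Fact 2.1(ii). As in Lemma 2.2, $\|P_{s_0}f-P^V_{s_0}f\|_\infty\le Ce^{-cR'}\|f\|_\infty$, and the marginals of $\mu$ and $\mu_V$ on $B_0(R)$ are within $Ce^{-cR'}$ of each other. Hence $\|P_{s_0}f\|_\infty\le C\|f\|_{L^2(\mu)}$.

For $|u|>R'$, (2.1) gives $\|\partial_uP_{s_0}f\|_\infty\le Ce^{-c|u|}\|f\|_\infty$. It follows that $\|P_{s_0}f\|_{3d}\le N^{o(1)}\|f\|_{L^2(\mu)}$. Apply the hypothesis to $P_{s_0}f$ and take the supremum over $f$. For every $W\subset\mathbb Z^d$ of diameter at most $R$, we obtain
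$$\chi^2\big(\nu P_t|_W\,,\ \mu|_W\big)\le N^{o(1)}e^{-2\kappa t}=N^{-1-\delta+o(1)}.\tag{4.1}$$

*Step 2: sparse support.* Choose $s_1=O(\log\log N)$ with $m_{s_1}\le(\log N)^{-5d}$. Call $v\in\mathbb T$ *open* if the all-plus and all-minus states, run with the updates in $B_v(L)\times[t,t+s_1]$, end up disagreeing at $v$. This has probability at most $(\log N)^{-4d}$, independently for sites more than $2L$ apart.

Let $k=\lceil\log N\rceil$. The probability that some ball of radius $20kL$ contains $k$ open sites, pairwise more than $2L$ apart, is at most
$$N(CkL)^{dk}(\log N)^{-4dk}=o(1).$$
Join open sites at distance at most $10L$. A component of diameter greater than $20kL$ would contain $k$ such sites. So with high probability the $L$-neighborhoods $W_1,W_2,\dots$ of the components have diameter at most $R$ and mutual distances greater than $8L$.

With high probability there is also no chain of length $L$ during $[t,t+s_1]$. Given such updates, $X_{t+s_1}$ is a function of the restriction of $X_t$ to $\bigcup W_i$. The same function applies to a stationary copy, and the updates are independent of the states at time $t$. So the distance from equilibrium at time $t+s_1$ is at most $o(1)$ plus the maximum, over such families $(W_i)$, of the distance between the two laws on $\bigcup W_i$ at time $t$.

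*Step 3: product measures.* By Lemma 2.2, these two laws are within $N^{-9}$ of $\bigotimes_i\nu P_t|_{W_i}$ and $\bigotimes_i\mu|_{W_i}$, respectively. Relative entropy is additive over products and is at most $\chi^2$. By Pinsker's inequality and (4.1), the squared total variation distance between the products is at most $N\cdot N^{-1-\delta+o(1)}=o(1)$. ∎

## 5. Lower bounds

### 5.1. Lower bounds from local observables

Let $\nu$ be $r$-local on $\mathbb T$, with $r=o(\log N)$. Say that the chain is *mixed at time $t$* if its distance from $\mu_n$ is at most $\epsilon$.

**Lemma 5.1.** *Suppose the chain is mixed at time $t$. If $f_v$ depends on the spins in $B_v(L)$ and $|f_v|\le1$, then*
$$\sum_{v\in\mathbb T}(\nu P_tf_v-\mu f_v)^2\le C_\epsilon L^d .$$

*Proof.* Replace $X_t$ and $X_\infty$ by their approximations from Lemma 2.2, at a negligible cost. Let $a_v$ be the difference of the two means of $f_v$, and let $S=\sum a_v^2$. The two means of $\sum a_vf_v$ differ by $S$. Both variances are at most $CL^dS$, because summands more than $4L$ apart are independent. By Chebyshev's inequality, the total variation distance is at least $1-CL^d/S$. ∎

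Let $\bar\nu$ be the average of the translates of the lift of $\nu$, and let $\Delta=\bar\nu-\mu$. If the chain is mixed at time $t$, then Lemma 5.1 gives $|\Delta P_tf_j|\le N^{-1/2+o(1)}$ for the functions of Proposition 2.5. Suppose also that $\kappa$ is regular and $e^{\kappa t}\le N^{(1-\delta)/2}$, with $\delta>0$ fixed. Then for large $n$, (2.5) gives
$$|\Delta P_sf|\le C\|f\|_{3d}e^{-\kappa s}\qquad(0\le s\le t,\ f\in\mathcal F).\tag{5.1}$$

*The bound $\frac1{2\kappa_\nu}\log N$ in Theorem 1.2.* In view of Theorem 1.1, proved below, we may assume $\kappa_\nu<2\gamma$. Take a regular $\kappa>\kappa_\nu$. If the chain were mixed at time $\frac{1-\delta}{2\kappa}\log N$ for infinitely many $n$, then (5.1) would hold for all $s$. This contradicts $\kappa>\kappa_\nu$. ∎

*The bound $\frac1{2\gamma_\pi}\log N$ in Theorem 1.4.* Let $\mathsf x_0$ be any deterministic state. The periodic function $y_t(v)=P_t\psi_v(\mathsf x_0)$ solves $\dot y=-y+h*y$, and $|y_0(v)|\ge0.9$. By (3.1),
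$$\sum_{v\in\mathbb T}y_t(v)^2\ge0.81\,Ne^{-2\gamma_\pi t}.$$
Now $\mu\psi=0$, and $\psi$ is within $e^{-cL}$ of a function of the spins in $B_0(L)$. By Lemma 5.1, the chain is not mixed at time $\frac{1-\delta}{2\gamma_\pi}\log N$. With Theorem 1.1, this matches the upper bound for the checkerboard. ∎

*Proof of Proposition 1.5.* The upper bound is the worst-case result of [LS16]. Let $t=\frac{1-\delta}{2\gamma}\log N$, let $\mathsf x_0$ be uniform, and let $y(v)=P_t\sigma_v(\mathsf x_0)$. Up to negligible errors, $y(v)$ depends only on the spins of $\mathsf x_0$ in $B_v(L)$.

The first-order Fourier coefficients of $P_t\sigma_0$ under $\mathcal U$ sum to $\mathcal U(q_t^0)\ge ce^{-\gamma t}$. By Parseval and Cauchy–Schwarz, $\mathbb E\,y(v)^2\ge cL^{-d}e^{-2\gamma t}$. Also $|y(v)|\le m_t\le Ce^{-\gamma t}$, so $\sum_vy(v)^2$ has variance at most $CNL^de^{-4\gamma t}$. Hence $\sum_vy(v)^2\ge N^{\delta-o(1)}$ with high probability, and Lemma 5.1 shows that the chain is not mixed. ∎

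### 5.2. Correlation lower bound

*Proof of Theorem 1.1.* Fix $0<\delta<1$ and let $t=\frac{1-\delta}{4\gamma}\log N$, so that $e^{2\gamma t}=N^{(1-\delta)/2}$. Suppose that the chain started from $\nu=\nu_n$ is mixed at time $t$ for infinitely many $n$, and restrict to these $n$. Then (5.1) holds for every regular $\kappa$.

For the lifted dynamics, define
$$C_t(x)=\frac1N\sum_{v\in\mathbb T}\operatorname{Cov}_\nu\big(X_t(v),X_t(v+x)\big),\qquad C_\infty(x)=\mu(\sigma_0\sigma_x),$$
and let $\hat C_t(z)=\sum_xe^{zx_1}C_t(x)$, and likewise for $\hat C_\infty$.

*Step 1: the covariances are close.* By Lemma 5.1, $|C_t(x)-C_\infty(x)|\le N^{-1/2+o(1)}$ for $|x|\le L$. By Lemma 2.2, both terms are at most $Ce^{-c|x|}$ for $|x|\ge10r$. Split the sum over $x$ at $|x|=A\log N$, with $A$ a large constant. This shows that, for some $\xi_1>0$ independent of $n$,
$$|\hat C_t(z)-\hat C_\infty(z)|\le N^{-1/2+\delta/4}\qquad(|z|\le\xi_1).\tag{5.2}$$

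*Step 2: an exact formula.* Differentiating $s\mapsto P_{t-s}(P_s\sigma_x\,P_s\sigma_y)$ gives
$$\operatorname{Cov}_\nu(X_t(x),X_t(y))=\operatorname{Cov}_\nu(P_t\sigma_x,P_t\sigma_y)+\int_0^t\nu P_{t-s}\sum_vc_v\,\partial_vP_s\sigma_x\,\partial_vP_s\sigma_y\,ds .$$
Multiply by $e^{z(y_1-x_1)}/N$, and sum over $x\in\mathbb T$ and $y\in\mathbb Z^d$. The triple sum is absolutely convergent and periodic, so we may restrict $v$ to $\mathbb T$ instead of $x$. With $\Phi_s(z)=c_0\,q_s^zq_s^{-z}\in\mathcal F$, we get
$$\hat C_t(z)=I(z)+\int_0^t\bar\nu P_{t-s}\Phi_s(z)\,ds,\tag{5.3}$$
where $I(z)$ is the corresponding sum of the initial covariances. By Proposition 2.4,
$$\Phi_s(z)=e^{2\Lambda(z)s}\big(\Phi_\infty(z)+O(e^{-\eta s})\big)\ \text{ in }\|\cdot\|_{3d},\qquad\Phi_\infty(z)=c_0\,g_zg_{-z}.\tag{5.4}$$

Let $\xi_*>0$ be the zero of $\Lambda$. Apply the same computation to $\mu$, and let the time tend to infinity. By positivity and Fubini's theorem,
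$$\hat C_\infty(z)=\int_0^\infty\mu\Phi_s(z)\,ds\qquad(|\operatorname{Re}z|<\xi_*).\tag{5.5}$$

*Step 3: the initial covariances.* For $f\in\mathcal F$, let $d_vf$ be the martingale difference of $f(X_0)$ at $U_v$, with the $U$'s revealed in lexicographic order. Then $\operatorname{Cov}_\nu(f,f')=\sum_v\mathbb E[d_vf\,d_vf']$. Rearranging as in Step 2,
$$I(z)=\frac1N\sum_{v\in\mathbb T}\mathbb E\big[Z_v(z)Z_v(-z)\big],\qquad Z_v(z)=\sum_ye^{z(y_1-v_1)}d_vP_t\sigma_y .$$
The variable $d_vf$ is a conditional expectation of the change in $f(X_0)$ when $U_v$ is resampled. Resampling changes only spins $u\in B_v(r)$, and we flip these one at a time. Since
$$\sum_ye^{z(y_1-v_1)}\partial_uP_t\sigma_y=e^{z(u_1-v_1)}\tau_uq_t^z,$$
we get $|Z_v(z)|\le2|B_0(r)|e^{|z|r}\|q_t^z\|_\infty$. As $r=o(\log N)$, (2.4) gives
$$|I(z)|\le N^{o(1)}\,|e^{2\Lambda(z)t}|,\tag{5.6}$$
locally uniformly on the domain of $\Lambda$.

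*Step 4: analytic continuation.* Define the holomorphic function
$$H(z)=2\Lambda(z)e^{-2\Lambda(z)t}\Big(I(z)+\int_0^t\Delta P_{t-s}\Phi_s(z)\,ds\Big)+\mu\Phi_\infty(z).$$
Since $\Lambda(\xi_*)=0$,
$$H(\xi_*)=\mu(c_0\,g_{\xi_*}g_{-\xi_*})>0,\tag{5.7}$$
and this number depends neither on $n$ nor on $\nu$.

Fix $0<\xi_0<\min\{\xi_1,\xi_*\}$. On $[\xi_0,\xi_*]$ we have $\Lambda\ge\Lambda(\xi_0)>-\gamma$. So there are a regular $\kappa<2\gamma$ and a thin complex neighborhood $\mathcal O$ of this segment on which $2\operatorname{Re}\Lambda\ge-\kappa$. By (5.1), (5.4) and (5.6), on $\mathcal O$,
$$|H(z)|\le N^{o(1)}+C\int_0^te^{-(2\operatorname{Re}\Lambda(z)+\kappa)(t-s)}ds\le N^{o(1)}.$$

Let $\mathbb D\subset\mathcal O$ be a small closed disc around $\xi_0$ on which $|z|<\min\{\xi_1,\xi_*\}$ and $\operatorname{Re}\Lambda<0$. On $\mathbb D$, by (5.3), (5.5) and (5.4), the bracket in the definition of $H$ equals
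$$\hat C_t-\hat C_\infty+\int_t^\infty\mu\Phi_s\,ds=\hat C_t-\hat C_\infty-\frac{e^{2\Lambda t}}{2\Lambda}\big(\mu\Phi_\infty+O(e^{-\eta t})\big).$$
Hence $H=2\Lambda e^{-2\Lambda t}(\hat C_t-\hat C_\infty)+O(e^{-\eta t})$ on $\mathbb D$. Since $|e^{-2\Lambda t}|\le N^{(1-\delta)/2}$ there, (5.2) gives $\sup_{\mathbb D}|H|\le N^{-c}$ for some $c>0$.

By the two-constants theorem, there is $\omega\in(0,1)$, depending only on $\mathcal O$, $\mathbb D$ and $\xi_*$, such that
$$|H(\xi_*)|\le\Big(\sup_{\mathbb D}|H|\Big)^\omega\Big(\sup_{\mathcal O}|H|\Big)^{1-\omega}\le N^{-c\omega+o(1)}\to0 .$$
This contradicts (5.7). ∎

This also completes the proofs of Theorems 1.2 and 1.4, and of Corollary 1.3.

## 6. Concluding remarks and open problems

We have shown that throughout the high-temperature phase, the best speed-up available from a local initial condition is a factor of $2$. The proof of the lower bound used neither reversibility nor the log-Sobolev inequality. Its inputs were monotonicity, lattice symmetry and the exponential decay of $m_t$.

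The optimal laws of Proposition 3.1 are not explicit. By Theorem 1.2, whether i.i.d. spins are optimal is now a question about the infinite lattice.

**Question 6.1.** Is $\kappa_{\mathcal U}\ge2\gamma$ for all $\beta<\beta_c$?

A positive answer would follow from a dynamical analogue of the Lebowitz inequality, stating that even functions relax at least twice as fast as the magnetization.

**Question 6.2.** Does $\mathsf x_{\rm alt}$ relax at every rate below $2\gamma$ for all $\beta$ between the dynamical transition and $\beta_c$?

By Theorem 1.1 and Proposition 4.1, this would prove the conjecture of [LS21] at those temperatures.

Finally, our argument relies on translation invariance, while the lower bound of [CL25] for the noisy voter model does not.

**Question 6.3.** On connected bounded-degree graphs of subexponential growth, at high temperature, can a deterministic initial state for the Ising dynamics be more than twice as fast as the worst one?
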